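\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb}
\usepackage{theorem}

\def\cM{{\cal M}}
\def\oM{{\overline{\cal M}}}
\def\cB{{\cal B}}
\def\qed{{\hfill $\diamondsuit$}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Sym{{\rm Sym}}
\def\one{{\bf 1}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

{\theorembodyfont{\rmfamily}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
}

\title{Tautological relations and universal relations\\ without semi-simplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Y.-P.~Lee conjectured that every universal relation of Gromov--Witten
theory comes from a relation in the cohomology of $\oM_{g,n}$. For
Givental's semi-simple potentials the conjecture is false, because the
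tautological ring is not Gorenstein. We study it for arbitrary
cohomological field theories (CohFTs). The answer turns out to depend
on the ring of coefficients.

If nilpotent coefficients are allowed, the conjecture is true for all
$g$ and~$n$. We construct a CohFT of finite rank that detects every
class of even degree on $\oM_{g,n}$.

Over $\C$ the conjecture is true on the moduli space of curves of
compact type. Indeed, every even class that vanishes on the divisor
of irreducible nodal curves is a value of a complex CohFT.

On the whole of $\oM_{g,n}$ the conjecture fails over $\C$ whenever
$g\geq 3$ and $2g+n\geq 24$. We give a nonzero tautological class whose
equation is satisfied by every CohFT over a reduced ring, and so by the
Gromov--Witten theory of every target. It follows that the scheme of
CohFTs on a fixed vector space need not be reduced.
\end{abstract}

\tableofcontents

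\section{Introduction}

\subsection{Lee's conjecture}

A linear combination $L$ of dual graphs, decorated with $\psi$- and
$\kappa$-classes, defines a tautological class
$[L]\in H^*(\oM_{g,n})$. If $[L]=0$, one calls $L$ a
{\em tautological relation}. The splitting axioms turn such a relation
into partial differential equations that hold for every target.
Y.-P.~Lee~\cite{Lee1,Lee2} conjectured the converse: if the equations
attached to $L$ hold universally, then $[L]=0$.

In Lee's formulation the theories to be tested are Givental's
semi-simple formal potentials. Faber, Shadrin and
Zvonkine~\cite{FSZ} proved that these potentials satisfy the equations
of $L$ as soon as $[L]$ is orthogonal to the tautological ring. Nonzero
tautological classes with this property were later found by Petersen
and Tommasi~\cite{PT,Petersen} in genus~$2$, and by
Canning~\cite{Canning} for all $g\geq2$ with $2g+n\geq24$. So
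semi-simple theories do not suffice.

Many targets, however, are not semi-simple, and a cohomological field
theory that is not semi-simple can take nontautological values, as
Pandharipande and Zvonkine showed in~\cite{PZ}. One may therefore hope
that the conjecture becomes true once all CohFTs are tested. Put
differently, do the axioms of Kontsevich and Manin~\cite{KM1} impose
any linear equations other than the tautological ones? This is the
question that we address.

Let $\Omega$ be a CohFT with unit. Its state space $V$ is
$\Z/2$-graded and finite-dimensional, and its coefficients lie in a
commutative $\C$-algebra~$B$ (Definition~\ref{Def:CohFT}). Denote by
$p:\oM_{g,n+n'}\to\oM_{g,n}$ the forgetful map. We say that $L$
{\em holds in} $\Omega$ if
\begin{equation}\label{Eq:holds}
\int\limits_{\oM_{g,n+n'}}\!\!\! p^*[L]\;
\Omega_{g,n+n'}(v_1,\dots,v_{n+n'})\prod_{i=1}^{n+n'}\psi_i^{d_i}=0
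\end{equation}
for all $n'\geq0$, all $d_i\geq0$, all $v_1,\dots,v_n\in V$ and all
even $v_{n+1},\dots,v_{n+n'}\in V$. Thus the equations are imposed at
even values of the times, as in~\cite{FSZ}, while odd vectors are allowed
on the legs and the edges of the graphs.

\subsection{The three answers}

With general coefficients the conjecture is true.

\begin{theorem}\label{Thm:Artin}
For every $g,n$ with $2g-2+n>0$ there are a finite-dimensional local
commutative $\C$-algebra $B$, a CohFT $\Omega$ with unit over $B$, and
vectors $a_1,\dots,a_n$ such that the map
$$
H^{\rm even}(\oM_{g,n})\to B,\qquad
\alpha\mapsto\int_{\oM_{g,n}}\alpha\;\Omega_{g,n}(a_1,\dots,a_n)
$$
is injective. In particular, $L$ holds in all CohFTs over all
commutative $\C$-algebras if and only if $L$ is a tautological relation.
\end{theorem}

For complex coefficients we prove the conjecture away from one boundary
divisor. Let $q:\oM_{g-1,n+2}\to\oM_{g,n}$ be the gluing map. The
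complement of its image is the space $\cM^{\rm ct}_{g,n}$ of curves of
compact type.

\begin{theorem}\label{Thm:ct}
Every class $\gamma\in H^{\rm even}(\oM_{g,n})$ with $q^*\gamma=0$ is a
value of a CohFT with unit over~$\C$. Consequently, if $L$ holds in all
complex CohFTs, then $[L]$ vanishes on $\cM^{\rm ct}_{g,n}$.
\end{theorem}

For $g=0$ the hypothesis is empty. For $g>0$ it is satisfied, for
instance, by the product of $\lambda_g$ with any even class. The main
theorem of~\cite{PZ} gives the same conclusion for classes that vanish
on {\em all} boundary divisors.

The remaining divisor is a real obstruction.

\begin{theorem}\label{Thm:false}
Let $g\geq3$ and $2g+n\geq24$. There is a linear combination $L$ of dual
graphs such that $[L]\neq0$ in $H^*(\oM_{g,n})$ and $L$ holds in every
CohFT over a reduced ring.
\end{theorem}

The Novikov ring of a smooth projective variety, with curve classes
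taken modulo torsion, is reduced. So Theorem~\ref{Thm:false} applies
to the Gromov--Witten theory of every such variety, with no
hypothesis on its quantum product or its odd cohomology. Together,
Theorems~\ref{Thm:Artin} and~\ref{Thm:false} show that the ideal
generated by the CohFT axioms is in general not radical
(Corollary~\ref{Cor:nonreduced}).

\bigskip

Here are the ingredients of the proofs and their origins.

\begin{enumerate}
\item
A metric and a unit can always be adjoined to a system of classes that
satisfies the splitting axioms (Section~\ref{Ssec:unit}). The
construction of the unit extends the one used in~\cite{PZ}.

\item
For Theorem~\ref{Thm:Artin} we define $B$ by generators and relations,
and use invariant theory to map it back to the homology of $\oM_{g,n}$.
The passage between graphs and invariants in large rank is classical,
see Procesi~\cite{Procesi} and Kontsevich~\cite{Kontsevich}. To keep $B$
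commutative we color the edges by their parity.

\item
For Theorem~\ref{Thm:ct} a state is a homology class on one side of a
separating node. Two states are paired by gluing them and evaluating
$\gamma$. This is modelled on the universal construction of topological
quantum field theories in~\cite{BHMV}.

\item
For Theorem~\ref{Thm:false} we start from the class on $\oM_{2,20}$
obtained by gluing two classes attached to the cusp form of weight~$12$.
It is tautological by~\cite{PT,Petersen}. We show that in any CohFT it
defines operators of square zero, and our equations say that these
operators have zero trace. The corresponding classes are nonzero because
they meet the bielliptic locus. This method of detection is due to Graber
and Pandharipande~\cite{GP} and van Zelm~\cite{vZ}, and was applied to
the Gorenstein problem by Canning~\cite{Canning}.
\end{enumerate}

These results stop short of the two main problems of the subject. They
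do not produce a list of all tautological relations. Nor do they decide
whether Gromov--Witten classes are always tautological, as Levine and
Pandharipande~\cite{LP} expect: the theories of Theorems~\ref{Thm:Artin}
and~\ref{Thm:ct} are built by hand, and we do not claim that they come
from targets.

\section{Cohomological field theories}

\subsection{The axioms}

Homology and cohomology have complex coefficients unless stated
otherwise. We identify them on $\oM_{g,n}$ by Poincar\'e duality, so we
may speak of tautological homology classes. All vector spaces are
$\Z/2$-graded, and tensor factors are permuted according to the Koszul
sign rule. The symbol $\pm$ denotes the sign given by this rule, and the
word ``symmetric'' is used in the graded sense. Rings of coefficients
are purely even.

Besides $q$ we use the gluing maps
$$
r:\oM_{g_1,n_1+1}\times\oM_{g_2,n_2+1}\to\oM_{g_1+g_2,n_1+n_2}.
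$$
More generally, $\xi_\Gamma$ denotes the gluing map of a stable
graph~$\Gamma$.

\begin{definition}\label{Def:CohFT}
A {\em splitting system} over $B$ consists of a finite-dimensional
complex vector space $V$, an even symmetric tensor
$\theta=\sum\theta'\otimes\theta''\in V\otimes V$, and even
$S_n$-invariant linear maps
$$
\Omega:H_*(\oM_{g,n})\otimes V^{\otimes n}\to B,\qquad 2g-2+n>0,
$$
such that
\begin{eqnarray}
\Omega(q_*y;\,v)&=&\sum\Omega(y;\,v,\theta',\theta''),\label{Eq:loop}\\
\Omega(r_*(y_1\otimes y_2);\,v,w)&=&
\sum\pm\,\Omega(y_1;\,v,\theta')\;\Omega(y_2;\,\theta'',w)\label{Eq:tree}
\end{eqnarray}
for all homology classes $y,y_1,y_2$ and all lists of vectors $v,w$ of
the appropriate lengths. We write
$\Omega_{g,n}(v)\in B\otimes H^*(\oM_{g,n})$ for the class
$y\mapsto\Omega(y;v)$.

A {\em CohFT with unit} is a splitting system in which $\theta$ is the
inverse of a nondegenerate form $\eta$, together with an even vector
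$\one$ such that
$$
\Omega_{g,n+1}(v,\one)=p^*\Omega_{g,n}(v),\qquad
\Omega_{0,3}(v_1,v_2,\one)=\eta(v_1,v_2).
$$
\end{definition}

\subsection{Adjoining a metric and a unit}\label{Ssec:unit}

The next proposition allows us to construct splitting systems only.

\begin{proposition}\label{Prop:unit}
Let $(W,\theta,\Omega)$ be a splitting system over $B$. There is a CohFT
with unit over $B$, with state space $W\oplus W^*\oplus\C^2$, whose
classes on vectors of $W$ are those of~$\Omega$.
\end{proposition}

\paragraph{Proof.}
{\bf 1.} Put $\widetilde W=W\oplus W^*$. Let $\widetilde\theta$ be the
sum of $\theta$ and the canonical symmetric tensor in
$(W\otimes W^*)\oplus(W^*\otimes W)$. It is nondegenerate. Extend
$\Omega$ to $\widetilde W$ by the projection onto $W$. This projection
takes $\widetilde\theta$ to $\theta$, so (\ref{Eq:loop}) and
(\ref{Eq:tree}) still hold. Denote by $\widetilde\eta$ the inverse of
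$\widetilde\theta$.

{\bf 2.} Put $V=\widetilde W\oplus\C\one\oplus\C\omega$, with $\one$ and
$\omega$ even, and take the tensor
$$
\widetilde\theta+\one\otimes\omega+\omega\otimes\one.
$$
Consider a list made of vectors $w_1,\dots,w_m\in\widetilde W$, of $l$
copies of $\omega$, and of any number of copies of $\one$. In genus $g$
we assign to it the following class:
$$
\begin{array}{ll}
\mbox{the pull-back of }\Omega_{g,m}(w_1,\dots,w_m)
   &\mbox{if } l=0\mbox{ and } 2g-2+m>0,\\
\widetilde\eta(w_1,w_2)&\mbox{if }(g,m,l)=(0,2,0),\\
2+\sum\widetilde\eta(\widetilde\theta',\widetilde\theta'')
   &\mbox{if }(g,m,l)=(1,0,0),\\
1&\mbox{if }(g,m,l)=(0,0,1),\\
0&\mbox{otherwise.}
\end{array}
$$
Symmetry and the two unit axioms are immediate.

{\bf 3.} We check (\ref{Eq:loop}), so that $g\geq1$. If $l>0$, both sides
vanish. Suppose $l=0$. The terms $\one\otimes\omega$ and
$\omega\otimes\one$ contribute only for $(g,m)=(1,0)$, and in this case
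the equation is the third line of the definition. In all other cases
$2g-2+m>0$, and the equation is the pull-back of the one for~$\Omega$.

{\bf 4.} We check (\ref{Eq:tree}). Call a side of the node {\em empty}
if it has genus~$0$ and carries only copies of $\one$. A side that
receives $\omega$ at the node gives $1$ if it is empty and $0$ if it is
not. An empty side that receives $\one$ or a vector of $\widetilde W$
gives~$0$. So, if one side is empty, the right-hand side
of~(\ref{Eq:tree}) is the class of the other side with $\one$ at the
node. This is the required restriction.

Suppose that neither side is empty. Then only $\widetilde\theta$
contributes. If $l>0$, both sides of the equation vanish. Let $l=0$. If
one side of the node has genus~$0$ and carries exactly one vector of
$\widetilde W$, the second line of the definition moves this vector to
the node of the other side, which again gives the required restriction.
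Otherwise both sides remain stable when the copies of $\one$ are
forgotten, and the equation is the pull-back of the one
for~$\Omega$.~\qed

\section{Nilpotent coefficients}

In this section we prove Theorem~\ref{Thm:Artin}. Fix $g$ and $n$, and put
$$
\chi=2g-2+n,\qquad D=3g-3+n.
$$
A connected stable graph of genus $g$ with $n$ legs has at most $D$
edges.

\subsection{Colored matchings}

Let $U_0$ be an even space of dimension $D$ and $U_1$ an odd space of
dimension $2D$. Choose nondegenerate symmetric tensors
$\theta_0\in U_0\otimes U_0$ and $\theta_1\in U_1\otimes U_1$. In
ungraded terms $\theta_1$ is symplectic. The reductive group
$$
G={\rm O}(D)\times{\rm Sp}(2D)
$$
acts on $U=U_0\oplus U_1$ and preserves both tensors.

Let $\Sigma$ be a finite set. A {\em colored matching} $(M,c)$ is a
partition $M$ of $\Sigma$ into pairs, together with a color
$c(e)\in\{0,1\}$ for each pair~$e$. It determines the tensor
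$$
\theta_{M,c}=\bigotimes_{e\in M}\theta_{c(e)}\;\in\; U^{\otimes\Sigma}.
$$
There is no choice of sign here, because $\theta_0$ and $\theta_1$ are
even and symmetric.

We recall the fundamental theorems of invariant theory~\cite{Weyl}. The
invariants of ${\rm O}(D)$, or of ${\rm Sp}(2D)$, in a tensor power of the
standard representation are spanned by the tensors of matchings, and
these tensors are linearly independent if the number of pairs is at
most~$D$. Split $U^{\otimes\Sigma}$ according to the parities of the
factors and apply this to each summand. We find that for
$|\Sigma|\leq2D$ the tensors $\theta_{M,c}$ form a basis of
$(U^{\otimes\Sigma})^G$. In this range we write the $G$-equivariant
projection onto the invariants as
$$
u\;\mapsto\;\sum_{M,c}\lambda_{M,c}(u)\,\theta_{M,c}.
$$

\begin{lemma}\label{Lem:projection}
Let $e$ be a pair disjoint from $\Sigma$, suppose that
$|\Sigma|+2\leq2D$, and let $\varepsilon\in\{0,1\}$. The projection of
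$u\otimes\theta_\varepsilon\in U^{\otimes(\Sigma\sqcup e)}$ equals
$$
\sum_{M,c}\lambda_{M,c}(u)\;\theta_{M,c}\otimes\theta_\varepsilon.
$$
\end{lemma}

\paragraph{Proof.}
The map $u\mapsto u\otimes\theta_\varepsilon$ is $G$-equivariant, so it
commutes with the projections onto the invariants.~\qed

\subsection{The ring of coefficients}

Let $W$ be the direct sum of $U$ and an even space with basis
$a_1,\dots,a_n$. Put $\theta=\theta_0+\theta_1\in W\otimes W$. Let $X$ be
the even part of the space of coinvariants
$$
\bigoplus_{0<2h-2+m\leq\chi}
\Bigl(H_*(\oM_{h,m})\otimes W^{\otimes m}\Bigr)_{S_m}.
$$
We give the summand with index $(h,m)$ the {\em weight} $2h-2+m$. For
homogeneous $y\in H_*(\oM_{h,m})$ and $w\in W^{\otimes m}$, denote by
$[y;w]$ the class of $y\otimes w$ in~$X$. This symbol is zero if
$y\otimes w$ is odd or has weight greater than~$\chi$.

Let $B$ be the quotient of the polynomial ring $\Sym(X)$ by the ideal
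generated by all monomials of weight greater than $\chi$ and by the
elements
\begin{eqnarray}
&&[q_*y;\,w]-\sum[y;\,w,\theta',\theta''],\label{Eq:relloop}\\
&&[r_*(y_1\otimes y_2);\,v,w]-
\sum\pm\,[y_1;\,v,\theta']\,[y_2;\,\theta'',w].\label{Eq:reltree}
\end{eqnarray}
These elements are homogeneous for the weight. The space $X$ is
finite-dimensional and has positive weights, so $B$ is a
finite-dimensional local algebra. By construction, $\Omega(y;w)=[y;w]$
is a splitting system over~$B$. The point is to show that the relations
do not make it collapse.

\begin{proposition}\label{Prop:retraction}
There is a linear map $F$ from the part of weight $\chi$ of $B$ to
$H_*(\oM_{g,n})$ such that
$$
F([y;a_1,\dots,a_n])=y
$$
for every $y\in H_{\rm even}(\oM_{g,n})$.
\end{proposition}

\paragraph{Proof.}
{\bf 1.} We first define $F$ on the part of weight $\chi$ of $\Sym(X)$.
Consider a monomial
$$
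P=[y_1;w_1]\cdots[y_k;w_k],\qquad y_j\in H_*(\oM_{h_j,m_j}),
$$
with all $y_j\otimes w_j$ even, in which each entry of each $w_j$ is
either one of the $a_i$ or a homogeneous vector of~$U$. We set $F(P)=0$
unless every $a_i$ occurs exactly once.

If this is the case, let $\Sigma$ be the set of the other positions, and
let $u\in U^{\otimes\Sigma}$ be the product of the vectors that occupy
them. A matching $M$ of $\Sigma$ defines a graph $\Gamma_M$. Its vertices
have genera $h_1,\dots,h_k$, its edges are the pairs of $M$, and its
$i$th leg is the position of~$a_i$. If $\Gamma_M$ is connected, it is a
stable graph of genus $g$, since $P$ has weight~$\chi$.

If no $\Gamma_M$ is connected, we set $F(P)=0$. Otherwise
$|\Sigma|\leq2D$, and we set
\begin{equation}\label{Eq:F}
F(P)=\pm\sum_{\substack{M,c\\ \Gamma_M\ {\rm connected}}}
\frac{\lambda_{M,c}(u)}{2^{\,b_1(\Gamma_M)}}\;
(\xi_{\Gamma_M})_*(y_1\otimes\dots\otimes y_k).
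\end{equation}
Here $b_1$ is the first Betti number, and the sign comes from moving all
the vectors to the right of all the classes~$y_j$. This expression is
multilinear. It is composed of even maps that commute with relabelling
the positions and the factors. Hence it is well defined on $\Sym(X)$.
For $P=[y;a_1,\dots,a_n]$ the set $\Sigma$ is empty, and $F(P)=y$.

{\bf 2.} It remains to show that $F$ kills the product of
(\ref{Eq:relloop}) or (\ref{Eq:reltree}) with a monomial of complementary
weight. We may assume that all classes and vectors are homogeneous. We
may also assume that the first term of the relation is even, for
otherwise the whole relation is zero in $\Sym(X)$. Write the product as
$P-P'$, where $P$ comes from the first term. The vectors $a_i$ occur in
the same way in $P$ and in $P'$, so we assume that each occurs once.

Let $\Sigma$ and $u$ be attached to $P$ as above. The set of positions of
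$P'$ is $\Sigma\sqcup e$, where the pair $e$ carries~$\theta$. For every
matching $M$ of $\Sigma$, the graph $\Gamma_M$ of $P$ is obtained from
the graph $\Gamma'_{M\cup e}$ of $P'$ by contracting~$e$. So one is
connected if and only if the other is, and in this case the two
push-forwards in~(\ref{Eq:F}) agree, with their Koszul signs.

If $|\Sigma|+2>2D$, no graph of $P'$ is connected. Then neither is any
graph of $P$, and $F(P)=F(P')=0$. So we may apply
Lemma~\ref{Lem:projection}. It shows that only matchings of the form
$M\cup e$ contribute to $F(P')$.

{\bf 2a.} In the case of (\ref{Eq:relloop}), the tensor of $P'$ is
$u\otimes(\theta_0+\theta_1)$. Each term of $F(P)$ thus appears twice in
$F(P')$, once for each color of~$e$. But $e$ is a loop, so
$b_1(\Gamma'_{M\cup e})=b_1(\Gamma_M)+1$. Therefore $F(P')=F(P)$.

{\bf 2b.} In the case of (\ref{Eq:reltree}), let $\varepsilon$ be the
parity of $y_1\otimes v$. The terms that come from
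$\theta_{1-\varepsilon}$ are products of odd symbols, which are zero. So
the tensor of $P'$ is $u\otimes\theta_\varepsilon$, and each term of
$F(P)$ appears once in $F(P')$. This time $e$ joins two different
vertices, so $b_1(\Gamma'_{M\cup e})=b_1(\Gamma_M)$. Again
$F(P')=F(P)$.~\qed

\paragraph{Proof of Theorem~\ref{Thm:Artin}.}
By Proposition~\ref{Prop:retraction}, the map
$y\mapsto\Omega(y;a_1,\dots,a_n)$ is injective on even homology.
Proposition~\ref{Prop:unit} extends $\Omega$ to a CohFT with unit. If $L$
holds in this theory, then Equation~(\ref{Eq:holds}) with $n'=0$ and
all $d_i=0$ gives $[L]=0$. The converse is clear.~\qed

\bigskip

The state space of the theory just constructed has even dimension
$2D+2n+2$ and odd dimension $4D$.

\section{Curves of compact type}

In this section we prove Theorem~\ref{Thm:ct}. Fix a class
$\gamma\in H^{\rm even}(\oM_{g,n})$ with $q^*\gamma=0$.

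\subsection{The state space}

A {\em type} is a pair $\tau=(h,I)$ with $0\leq h\leq g$ and
$I\subset\{1,\dots,n\}$. Its {\em complement} is $\tau^c=(g-h,I^c)$. We
call $\tau$ a {\em side} if both $\oM_{h,I\cup\{*\}}$ and
$\oM_{g-h,I^c\cup\{*\}}$ are moduli spaces of stable curves. For a side
$\tau$ put
$$
A_\tau=H_*(\oM_{h,I\cup\{*\}}).
$$
Define a bilinear form $b$ on $A=\bigoplus A_\tau$ by
$$
b(x,x')=\langle\gamma,\,r_*(x\otimes x')\rangle
\qquad\mbox{for } x\in A_\tau,\ x'\in A_{\tau^c},
$$
and by zero on all other pairs of summands. This form is even and
symmetric, and its kernel is the sum of its intersections with
the~$A_\tau$. Thus $A'=A/\ker b$ is a direct sum of spaces $A'_\tau$, and
$b$ has an inverse
$$
\theta\in\bigoplus_\tau A'_\tau\otimes A'_{\tau^c},\qquad
\sum b(x,\theta')\,b(\theta'',x')=b(x,x').
$$
Let $W$ be the direct sum of $A'$ and an even space with basis
$a_1,\dots,a_n$. The vector $a_i$ is given the type $(0,\{i\})$. Note
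that no summand of $W$ has type $(0,\emptyset)$.

\subsection{The classes}

Let $z\in H_*(\oM_{h,m})$, and let $w_1,\dots,w_m\in W$ have types
$(h_1,I_1),\dots,(h_m,I_m)$. We call these data {\em complete} if
$$
h+h_1+\dots+h_m=g\qquad\mbox{and}\qquad
I_1\sqcup\dots\sqcup I_m=\{1,\dots,n\}.
$$
In this case we form a class $z\circ(w_1,\dots,w_m)$ on $\oM_{g,n}$ as
follows. If $w_j\in A'$, we glue a representative of $w_j$ to the $j$th
marked point of~$z$. If $w_j=a_i$, we give this point the label~$i$. Set
$$
\Omega(z;w_1,\dots,w_m)=\langle\gamma,\,z\circ(w_1,\dots,w_m)\rangle.
$$
As a function of the representative of $w_j$, this number has the form
$\pm b(x,w_j)$, where $x$ is glued from $z$ and the other vectors. So it
does not depend on the representatives. For data that are not complete
we set $\Omega=0$.

\begin{proposition}\label{Prop:trees}
The triple $(W,\theta,\Omega)$ is a splitting system over $\C$, and
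$\Omega_{g,n}(a_1,\dots,a_n)=\gamma$.
\end{proposition}

\paragraph{Proof.}
Evenness, symmetry and the last assertion are clear.

Consider Equation~(\ref{Eq:tree}) for the data $(z_1;v)$ and $(z_2;w)$.
Suppose first that the glued data are complete. Attach the vectors $v$
to $z_1$ and the vectors $w$ to $z_2$, leaving the two branches of the
node free. We obtain classes $x_1\in A_\tau$ and $x_2\in A_{\tau^c}$ for
some side~$\tau$. Up to a common Koszul sign, the left-hand side
of~(\ref{Eq:tree}) is $b(x_1,x_2)$ and the right-hand side is
$\sum b(x_1,\theta')\,b(\theta'',x_2)$. These are equal.

Suppose now that the glued data are not complete, so that the left-hand
side is zero. Take a term on the right with $\theta'$ of type $\sigma$
and $\theta''$ of type $\sigma^c$. If it were nonzero, the genera and the
labels of $(z_1;v)$ would add up to $\sigma^c$, and those of $(z_2;w)$
to~$\sigma$. The glued data would then be complete. So the right-hand
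side is zero too.

Both sides of Equation~(\ref{Eq:loop}) vanish. On the left, if the data
are complete, $\gamma$ is evaluated on a class pushed forward by~$q$. On
the right, the types of $\theta'$ and $\theta''$ already exhaust the
genus and the labels. Complete data would therefore have a central
vertex of genus~$0$ with no other marked point, and such a vertex is
unstable.~\qed

\paragraph{Proof of Theorem~\ref{Thm:ct}.}
The first assertion follows from Propositions~\ref{Prop:trees}
and~\ref{Prop:unit}. If $L$ holds in all complex CohFTs, it follows that
$[L]$ is orthogonal to $\ker q^*$. By Poincar\'e duality $[L]$ then lies
in the image of $q_*$, so it vanishes on $\cM^{\rm ct}_{g,n}$.~\qed

\section{A universal relation that is not tautological}

In this section we prove Theorem~\ref{Thm:false}. We construct a
tautological class $K_3$ on $\oM_{3,18}$, show that it holds in every
theory over a reduced ring, and then show that it is not zero.

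\subsection{The cusp form of weight 12}

Put $S=H_{11}(\oM_{1,11})\cong H^{11}(\oM_{1,11})$. We use the following
known results.

\begin{enumerate}
\item[(A)]
The space $S$ has dimension~$2$, and its $\ell$-adic version is the
Galois representation attached to the discriminant cusp
form~\cite{Deligne,CF}. For $\ell$ large enough the image of this
representation contains ${\rm SL}_2(\Z_\ell)$, by the theorem of Serre
and Swinnerton-Dyer~\cite{SD}.

\item[(B)]
The classes of $S$ pull back to zero under all the gluing maps to
$\oM_{1,11}$, since the sources of these maps have no odd cohomology
(see~\cite{GP,PZ}).

\item[(C)]
Every class in $H^{24}(\oM_{2,20})$ is tautological
(\cite{PT,Petersen}; the statement appears in this form
in~\cite{Canning}, Section~3.2).

\item[(D)]
Let $\cB\subset\oM_{12}$ be the closure of the locus of bielliptic
curves. It has codimension~$11$. Let
$\iota:\oM_{1,11}\times\oM_{1,11}\to\oM_{12}$ be the map that glues the
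$i$th point of the first curve to the $i$th point of the second for
every~$i$. Then $\iota^*[\cB]$ is the sum of a nonzero multiple of the
diagonal and an algebraic cycle supported on the boundary of the
product (van Zelm~\cite{vZ}).
\end{enumerate}

\begin{lemma}\label{Lem:square}
Let $\rho:\oM_{1,11}\times\oM_{1,11}\to\oM_{2,20}$ be a map that glues
any marked point of the first curve to any marked point of the second.
Then $\rho_*(s\otimes s)=0$ for all $s\in S$.
\end{lemma}

\paragraph{Proof.}
The statement is that a linear map defined over $\Q$ vanishes on the
three-dimensional subspace spanned by the tensors $s\otimes s$. We may
check it in $\ell$-adic cohomology for a large~$\ell$. The map $\rho$ is
defined over $\Q$, so $\rho_*$ commutes with the Galois action up to a
Tate twist. By~(A) our subspace is an irreducible Galois representation.
Its image lies in $H^{24}(\oM_{2,20})$, which by~(C) is spanned by
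classes of cycles defined over~$\Q$. The Galois group acts there by a
single character, so the image is zero.~\qed

\bigskip

Fix a basis $s,t$ of $S$ defined over $\Q$. For $2\leq g\leq12$, glue the
$i$th point of the first curve to the $i$th point of the second for
$i=1,\dots,g-1$, and denote by
$$
K_g\in H_{22}(\oM_{g,24-2g})
$$
the push-forward of $s\otimes t$. The class $K_2$ is tautological by~(C).
Since $K_{g+1}=q_*K_g$, all the $K_g$ are tautological.

Let $x$ and $y$ be the two marked points of $K_2$ that are glued to form
$K_3$. They lie on different elliptic components.

\begin{lemma}\label{Lem:chain}
Let $r:\oM_{2,20}\times\oM_{2,20}\to\oM_{4,38}$ glue the point $y$ of the
first curve to the point $x$ of the second. Then
$r_*(K_2\otimes K_2)=0$.
\end{lemma}

\paragraph{Proof.}
This class equals $\zeta_*(s\otimes t\otimes s\otimes t)$, where
$\zeta:(\oM_{1,11})^4\to\oM_{4,38}$ is the gluing map of a chain of four
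elliptic curves. We may perform any one of the three gluings first. By
Lemma~\ref{Lem:square}, the multilinear map $\zeta_*$ on $S^{\otimes4}$
therefore vanishes whenever two consecutive arguments coincide. Hence it
is alternating. Since $\dim S=2$, it is zero.~\qed

\subsection{The trace of an operator of square zero}

\begin{proposition}\label{Prop:trace}
Let $(V,\theta,\Omega)$ be a splitting system over a reduced ring $B$.
Then $\Omega(K_3;a)=0$ for all $a\in V^{\otimes18}$.
\end{proposition}

\paragraph{Proof.}
For odd $a$ this holds by parity, so let $a$ be even. Define an even
bilinear form $\beta$ and an even endomorphism $T$ of $B\otimes V$ by
$$
\beta(v,w)=\Omega(K_2;\,v,a,w),\qquad
T(v)=\sum\beta(v,\theta')\,\theta'',
$$
where $v$ is placed at $x$ and $w$ at~$y$. Equation~(\ref{Eq:tree}) and
Lemma~\ref{Lem:chain} give
$$
\sum\beta(v,\theta')\,\beta(\theta'',w)
=\Omega\bigl(r_*(K_2\otimes K_2);\,v,a,a,w\bigr)=0.
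$$
No signs appear, because $K_2$ and $a$ are even. Thus $T^2=0$.

The trace of a nilpotent matrix over a commutative ring is nilpotent,
since it vanishes modulo every prime ideal. As $B$ is reduced, the
traces of $T$ on the even and on the odd part of $B\otimes V$ both
vanish. By Equation~(\ref{Eq:loop}) and the symmetry of $\theta$, their
difference is
$$
\sum\beta(\theta',\theta'')=\Omega(K_3;a).
$$
\qed

\bigskip

Next we add the descendants.

\begin{proposition}\label{Prop:descendants}
Let $\Gamma$ be a stable graph. Decorate one of its vertices with $K_3$
and the others with arbitrary homology classes, and let $u$ be the
push-forward by $\xi_\Gamma$. Then Equation~{\rm(\ref{Eq:holds})}, with
$u$ in place of $[L]$, is satisfied in every CohFT over a reduced ring.
\end{proposition}

\paragraph{Proof.}
{\bf 1.} The class $p^*u$ is a sum over the ways of distributing the
$n'$ additional points among the vertices of~$\Gamma$. The $\psi$-classes
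restrict to $\psi$-classes of the vertices. By the splitting axioms it is
therefore enough to treat $u=K_3$.

{\bf 2.} We reduce to the case $d_1=\dots=d_{18}=0$. In genus~$1$ the
$\psi$-classes are linear combinations of boundary divisors, so (B) gives
$\psi_iK_3=0$. On $\oM_{3,18+n'}$ the difference $\psi_i-p^*\psi_i$,
$i\leq18$, is the sum of the divisors on which the $i$th point lies on a
rational component together with some of the additional points only.
Hence $\psi_i\,p^*K_3$ is a sum of classes obtained by gluing a genus~$0$
moduli space to a pull-back of $K_3$ with fewer additional points. If
some $d_i$ with $i\leq18$ is positive, we conclude by
Equation~(\ref{Eq:tree}) and induction on~$n'$.

{\bf 3.} Let $e_1,\dots,e_{n'}$ be the even vectors at the additional
points and $k_1,\dots,k_{n'}$ the exponents of their $\psi$-classes.
Introduce formal variables $t_1,\dots,t_{n'}$ and put
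$E(z)=\sum t_j\,e_j\,z^{k_j}$. Consider the translated classes
$$
\Omega^E_{h,m}(v)=\sum_{k\geq0}\frac1{k!}\;
p_*\,\Omega_{h,m+k}\bigl(v,E(\psi_{m+1}),\dots,E(\psi_{m+k})\bigr).
$$
By the description of the pull-back of a gluing map used in Step~1, they
form a splitting system over $B[[t_1,\dots,t_{n'}]]$. This ring is
reduced, so $\Omega^E(K_3;a)=0$ by Proposition~\ref{Prop:trace}. The
integral that we need is the coefficient of $t_1\cdots t_{n'}$ in this
series.~\qed

\subsection{Nonvanishing}

\begin{lemma}\label{Lem:nonzero}
We have $\langle[\cB],K_{12}\rangle\neq0$. In particular, $K_g\neq0$ for
$2\leq g\leq12$.
\end{lemma}

\paragraph{Proof.}
This number is $\langle\iota^*[\cB],s\otimes t\rangle$. By~(B), the
boundary term in~(D) does not contribute. The diagonal contributes a
nonzero multiple of the intersection number of $s$ and $t$. This is not
zero, because the intersection form on $S$ is symplectic. Finally,
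$K_{12}$ is a push-forward of each~$K_g$.~\qed

\paragraph{Proof of Theorem~\ref{Thm:false}.}
For each pair $(g,n)$ we exhibit a nonzero tautological class $u_{g,n}$
of the form considered in Proposition~\ref{Prop:descendants}. Any $L$
with $[L]=u_{g,n}$ is then as required. Note that $K_g$ has this form for
$3\leq g\leq12$.

{\bf 1.} If $2g+n=24$, take $u_{g,n}=K_g$.

{\bf 2.} Let $g\leq11$ and $2g+n>24$. To one marked point of $K_g$ attach
a fixed rational curve that carries this marking and the $2g+n-24$ new
ones. Forgetting the new points sends the resulting class to $K_g$, so
it is nonzero.

{\bf 3.} Let $g=12$ and $n\geq1$. Glue both marked points of $K_{11}$ to
a fixed rational curve that carries the $n$ markings. Forgetting the
markings sends the resulting class to $K_{12}$.

{\bf 4.} Let $g=12+h$ with $h\geq1$. Take
$$
u_{g,n}=r_*\bigl(u_{12,n+1}\otimes[\oM_{h,1}]\bigr).
$$
Forgetting the markings sends $u_{g,n}$ to $u_{g,0}$, so we may assume
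that $n=0$. Then $u_{g,0}$ is pushed forward from
$$
\oM_\Gamma=\oM_{1,11}\times\oM_{1,11}\times\oM_{0,3}\times\oM_{h,1}.
$$
The first three vertices of $\Gamma$ form a subgraph of genus~$12$
without separating edges. The last vertex is attached to the third by an
edge~$e$. We pair $u_{g,0}$ with the class
$$
\gamma=r_*\bigl(p^*[\cB]\otimes\psi^{3h-3}\bigr),\qquad
r:\oM_{12,1}\times\oM_{h,1}\to\oM_g.
$$

By the excess intersection formula (\cite{GP}, Appendix~A),
$\xi_\Gamma^*\gamma$ is a sum over the choices of a separating edge with
a first side of genus~$12$ and a second side of genus~$h$. This edge is
either $e$, or a new edge that arises from a degeneration of one vertex
of~$\Gamma$.

If an elliptic vertex decorated with $s$ or $t$ degenerates, the term
does not contribute, by~(B). In all other terms these two vertices lie
on the same side of the chosen edge. If this is the second side, the
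class pulled back to their moduli spaces is a polynomial in
$\psi$-classes, and it pairs to zero with the odd classes $s$ and~$t$. So
they lie on the first side, which then contains the whole subgraph of
genus~$12$. A new separating edge in $\oM_{h,1}$ would, by stability,
add positive genus to that side. Hence the chosen edge is~$e$.

The excess class of $e$ is minus the sum of the $\psi$-classes at its
two ends, and the one on $\oM_{0,3}$ vanishes. We obtain
$$
\langle\gamma,u_{g,0}\rangle
=-\langle[\cB],K_{12}\rangle\int\limits_{\oM_{h,1}}\psi^{3h-2}
=-\frac{\langle[\cB],K_{12}\rangle}{24^h\,h!},
$$
which is nonzero by Lemma~\ref{Lem:nonzero}.~\qed

\subsection{The scheme of cohomological field theories}

Fix $(V,\eta,\one)$. The CohFTs with unit on these data are the points
of an affine scheme. Its ring of functions is generated by the symbols
$\Omega(y;v)$, subject to the axioms of Definition~\ref{Def:CohFT}.

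\begin{corollary}\label{Cor:nonreduced}
For a suitable $(V,\eta,\one)$, of even dimension $86$ and odd
dimension~$96$, this scheme is not reduced.
\end{corollary}

\paragraph{Proof.}
Take the state space given by Theorem~\ref{Thm:Artin} for
$(g,n)=(3,18)$. The function $\Omega(K_3;a_1,\dots,a_{18})$ is nonzero by
that theorem and Lemma~\ref{Lem:nonzero}. By
Proposition~\ref{Prop:trace} it vanishes modulo the nilradical.~\qed

\begin{remark}
Lemma~\ref{Lem:chain} is a tautological relation in genus~$4$. So the
equation of Proposition~\ref{Prop:trace} does follow from a tautological
relation, but not linearly: the deduction uses that $V$ is
finite-dimensional and that $B$ has no nilpotents.
\end{remark}

\begin{remark}
Odd states cannot be avoided in Theorem~\ref{Thm:Artin}. If $V$ is purely
even, then $\Omega$ vanishes on odd homology, and the nonzero class $K_2$
holds in $\Omega$ for any~$B$.
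\end{remark}

\begin{remark}
Two questions are left open. We do not know whether $K_2$ holds in every
complex CohFT with odd states; this would extend
Theorem~\ref{Thm:false} to genus~$2$. Nor do we know whether
Theorem~\ref{Thm:false} remains true when the additional vectors
in~(\ref{Eq:holds}) may be odd. The translation in the proof of
Proposition~\ref{Prop:descendants} would then introduce nilpotent
variables. Theorems~\ref{Thm:Artin} and~\ref{Thm:ct} use no additional
points, so they are valid with either convention.
\end{remark}

\end{document}
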